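\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Flying wings for higher order mean curvature flows]
{Classification of Flying Wings for Higher Order Mean Curvature Flows in $\R^n\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete convex translators to the $r$-th mean curvature flow in $\R^n\times\R$, $1\le r<n$, without symmetry assumptions. We show that the asymptotic cone of such a translator has dimension at most $n-r+1$, with equality precisely when it is bounded in $r$ orthogonal horizontal directions. We classify all translators attaining equality, which we call wings. They correspond bijectively to the pairs $(D,\mu)$, where $D\subset\R^r$ is any bounded convex domain whose volume is at least that of the unit $r$-hemisphere, and $\mu$ is any nonzero finite measure on a sphere of $\R^{n-r}$ whose radius is determined by that volume. In particular, for $r=n-1$, every $D$ of larger volume carries exactly one strictly convex wing, up to translations. This connects Urbas's classification of translators to Gaussian curvature flow with the existence and uniqueness theorem of Hoffman--Ilmanen--Mart\'in--White for $\Delta$-wings.
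\end{abstract}

\maketitle

\section{Introduction}

A hypersurface of $\R^n\times\R$ moves by vertical translations under the $r$-th mean curvature flow ($r$-MCF) when it satisfies $H_r=\Theta$. Here, $H_r$ is the $r$-th elementary symmetric function of the principal curvatures, and $\Theta$ is the vertical component of the unit normal. Such hypersurfaces are called $r$-\emph{translators}. The convex ones are basic models for singularities and for the long time behavior of the flow, and one would like to know all of them.

Much is known for $r=1$. Wang~\cite{wang} proved that a convex translating graph is either entire or defined over a slab. The strictly convex translators of the second kind are called \emph{flying wings}. For $n=2$, Hoffman, Ilmanen, Mart\'in, and White~\cite{himw}, using the convexity theorem of Spruck and Xiao~\cite{sx}, showed that each strip of width greater than $\pi$ carries exactly one of them, the $\Delta$-\emph{wing}. In higher dimensions, examples were constructed in~\cite{wang,himw} and by Bourni, Langford, and Tinaglia~\cite{blt1,blt2}, who obtained rotational wings and wings modeled on regular polytopes and simplices. The asymptotically cylindrical translators were classified by Bamler and Lai~\cite{bl}. At the other extreme, $r=n$, Urbas~\cite{urbas} proved that the convex translators correspond to the bounded convex domains of a fixed volume.

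For $1<r<n$, de Lima and Pipoli~\cite{dlp} constructed and classified the $r$-translators which are invariant by rotations or by the translations of a hyperplane. In Euclidean space they found bowls and catenoids, and observed that the grim reaper degenerates into a vertical hyperplane. Later work includes~\cite{ldf,torres}, on rotational translators in greater generality, and the half-space theorems of~\cite{abs}. We also mention the rotational ancient solutions of fully nonlinear flows in slabs obtained in~\cite{rl}, and the proof in~\cite{lwzz} that $r$-MCF contracts closed strictly convex hypersurfaces to round points. To our knowledge, no flying wings have been constructed for $1<r<n$.

In this paper, we construct and classify them for all $r<n$. The role of the slab is played by the cylinders $D\times\R^{n-r}$, with $D\subset\R^r$ bounded and convex, and we call a convex $r$-translator over such a cylinder a \emph{wing}. The wings are exactly the convex $r$-translators whose asymptotic cone has the largest possible dimension (Theorem~\ref{th-cone}). We prove that $D$ carries a wing if and only if its volume is $|D|=\omega\sqrt{1+a^2}$ for some $a\ge0$, where $\omega=|\s^r|/2$. In that case, the wings over $D$ are in one-to-one correspondence with the nonzero finite measures $\mu$ on the sphere of radius $a$ of $\R^{n-r}$ (Theorem~\ref{th-classification}). The wing of $\mu$ is asymptotic to the graph of
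\[
v(x)+\frac1\lambda\log\int e^{\lambda\xi\cdot y}\,d\mu(\xi),\qquad (x,y)\in D\times\R^{n-r},
\]
where $v$ is a multiple of Urbas's translator over $D$, and $\lambda$ is an explicit function of the volume and the mean width of $D$. No regularity of $\partial D$ is assumed. As in Urbas's theorem, a wing may have a vertical part, but it is a complete smooth graph when $D$ is uniformly convex. For $r=n-1$, which includes the scalar curvature flow in $\R^4$, we obtain existence and uniqueness of $\Delta$-wings in every dimension (Theorem~\ref{th-delta}). Translators with smaller asymptotic cones, such as the entire ones, are not classified here.

Our method is to view the slices of a wing as approximate solutions of an optimal transport problem with target $D$. Counting mass in this problem shows that $\psi(y)=\min_x u(x,y)$, where $u$ is the height function, almost solves
\begin{equation}\label{eq-model}
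\Delta\psi=\lambda(a^2-|\nabla\psi|^2).
\end{equation}
One inequality comes from averaging the Legendre transform of $u$, and the other from an Alexandrov--Bakelman--Pucci argument. Neither requires the behavior of $u$ near $\partial D$, where the equation degenerates. The measure appears because~\eqref{eq-model} is linear in $e^{\lambda\psi}$. Monneau, Roquejoffre, and Roussier-Michon~\cite{mrr} used the solutions of~\eqref{eq-model}, written in terms of measures, as barriers for travelling graphs of the forced mean curvature flow.

Section~\ref{sec-prel} collects facts on convex functions and on Urbas's translator. In Section~\ref{sec-translators}, we introduce wings and characterize them by their cones. Section~\ref{sec-compact} contains the compactness results. In Section~\ref{sec-asymptotic}, we associate a measure to each wing, and in Section~\ref{sec-existence} we show that every measure occurs. Section~\ref{sec-uniqueness} proves uniqueness and completes the classification.

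\section{Preliminaries}\label{sec-prel}

We fix $1\le r<n$ and set $m=n-r$. Points of $\R^n=\R^r\times\R^m$ are written $X=(x,y)$, and slopes are written $P=(p,q)$. For a vector $\xi$, we put
\[
\jb\xi=\sqrt{1+|\xi|^2},\qquad g_\xi=I+\xi\otimes\xi.
\]
For matrices, $A:A'=\tr(AA')$, and $\sigma_j(A)$ is the $j$-th elementary symmetric function of the eigenvalues. The support function of a convex set $K$ is $h_K$. Measures are nonnegative Borel measures.

\subsection{Convex functions}
We refer to~\cite{rock,rw} for the following facts. Convex functions are taken lower semicontinuous, with value $+\infty$ outside their domains, and $f^*$ is the Legendre transform of $f$. We call $f$ \emph{steep} if it is $C^1$ in the nonempty interior of its domain and $|\nabla f|\to\infty$ at each boundary point. The last condition means that $f$ has no subgradient at boundary points.

Convergence of convex functions means convergence of epigraphs. It is preserved by the Legendre transform, and implies locally uniform convergence of the maps $(I+\partial f)^{-1}$. If the domain of the limit has interior points, it amounts to locally uniform convergence off the boundary of that domain.

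Pointwise Hessians of nonsmooth convex functions are taken in Alexandrov's sense. One always has $\int\det\nabla^2f\le|\partial f(\R^r)|$. If $\bar u$ is convex, $f=\bar u^*$, and $Z$ is a Borel set on which $\nabla^2\bar u$ exists and is positive definite, then $\nabla^2f(\nabla\bar u)=(\nabla^2\bar u)^{-1}$ on $Z$, and (cf.~\cite{mccann})
\begin{equation}\label{eq-area}
|Z|=\int_{\nabla\bar u(Z)}\det\nabla^2f\,dp.
\end{equation}

\subsection{The profile of a convex domain}
Let $\omega=|\s^r|/2=\int_{\R^r}\jb p^{-r-1}dp$, and define
\[
\rho_q(p)=\jb q^2\jb P^{-r-1},\qquad M_q(p)=\rho_q(p)\Big(I+\frac{p\otimes p}{\jb q^2}\Big).
\]
Note that $\int\rho_q\,dp=\omega\jb q$. Given a bounded convex domain $D\subset\R^r$ with $|D|\ge\omega$, which we may assume to contain the origin, we set
\begin{equation}\label{eq-constants}
b=\frac{|D|}\omega,\qquad a=\sqrt{b^2-1},\qquad w_D=\int_{\s^{r-1}}h_D,\qquad \lambda=\frac{\omega}{2bw_D},
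\end{equation}
and $\delta=\delta(q)=a^2-|q|^2$. We write $\rho$ and $M$ for $\rho_q$ and $M_q$ with $|q|=a$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$, $r$, and $D$. For $|q|,|q'|\le a$, one checks directly that
\begin{equation}\label{eq-weights}
\begin{gathered}
|\rho_q-\rho_{q'}|\le C|\delta(q)-\delta(q')|\rho,\qquad \rho_q\le\rho\ \text{ for }|p|\ge C,\\
(1-C\delta)M\le M_q\le(1+C\delta)M,\\
\lambda w_D\delta\le|D|-\omega\jb q\le\lambda w_D\delta(1+C\delta).
\end{gathered}
\end{equation}

Since $\int\rho=|D|$, there is a smooth convex function $V$ on $\R^r$ such that
\[
\det\nabla^2V=\rho,\qquad V(0)=0,\qquad \nabla V\colon\R^r\to D\ \text{ is a diffeomorphism}
\]
(see~\cite[Theorem 1]{cef}, and also~\cite{urbas}). We call $v=V^*$ the \emph{profile} of $D$. The graph of $v/b$ is Urbas's translator over $D$, which has speed $1/b$.

For $d,\Lambda>0$, let $\Gamma$ be the radial function on $\R^r$ with $\Gamma(0)=0$ and radial derivative $\frac d\pi\arctan(|p|/\Lambda)$. Then $\nabla^2\Gamma>0$, the eigenvalues of $g_p\nabla^2\Gamma$ are bounded, and
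\begin{equation}\label{eq-Gamma}
\nabla\Gamma(\R^r)=B_{d/2},\qquad \lim_{|p|\to\infty}|p|^{r+1}\det\nabla^2\Gamma=\frac{d^r\Lambda}{2^{r-1}\pi}\cdot
\end{equation}
Finally, for an $r\times r$ matrix $G\ge0$, we put $J(p,G)=\jb p^{-r-1}\sum_{j=1}^r\sigma_j(g_pG)$.

\begin{proposition}\label{prop-flux}
Let $f$ be a convex function on $\R^r$ with subgradients in $\overline D$.
\begin{itemize}
\item[\rm i)] $\int J(p,\nabla^2f)\,dp\le|D+B_1|$.
\item[\rm ii)] The measure $M:\nabla^2f$ has total mass at most $w_D$. If $R\ge1$ and $|D\setminus\partial f(B_{\sqrt R})|\le\theta$, its mass in $\overline B_R$ is at least $w_D-C(\theta^{1/r}+R^{-1/2})$.
\item[\rm iii)] The function $V$ satisfies $\nabla^2V\le C\jb pI$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Since $\nabla^2\jb p=\jb p^{-1}g_p^{-1}$, we have
\[
\det(G+\nabla^2\jb p)=\sum_{j=0}^r\jb p^{j-r-2}\sigma_j(g_pG)\ge J(p,G),
\]
and the subgradients of $f+\jb p$ lie in $D+B_1$.

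(ii) The rows of $M$ are divergence free. Hence, for almost every $R$, the mass of $B_R$ is
\[
(1+b^2/R^2)^{\frac{1-r}2}\int_{\s^{r-1}}\nabla f(Re)\cdot e\,de\le w_D.
\]
A cap of $D$ of depth $t$ has volume at least $ct^r$. So, for each unit vector $e$, there are $p_0\in B_{\sqrt R}$ and $x\in\partial f(p_0)$ with $x\cdot e\ge h_D(e)-C\theta^{1/r}$. The inequality $(\nabla f(Re)-x)\cdot(Re-p_0)\ge0$ gives $\nabla f(Re)\cdot e\ge x\cdot e-CR^{-1/2}$, and (ii) follows.

(iii) Let $L=(\nabla^2V)^{-1}:\nabla^2$. Take $B_d\subset D$, and $\Lambda$, $R_0$ such that $\det\nabla^2\Gamma\ge2^r\rho$ outside $B_{R_0}$. Then $Y=V-\Gamma$ tends to $+\infty$, and $LY\le-r$ outside $B_{R_0}$ by the inequality of the means. The second difference $V_\xi=V(\cdot+\xi)+V(\cdot-\xi)-2V$ is bounded, and concavity of $\log\det$ gives $LV_\xi\ge-C_1|\xi|^2$. Thus, $V_\xi-2C_1|\xi|^2Y$ attains its maximum in $\overline B_{R_0}$. Divide by $|\xi|^2$ and let $\xi\to0$.
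\end{proof}

From now on, we fix the exponents
\[
\alpha=\frac1{4r}\quad\text{and}\quad\gamma=\frac{\alpha^2}6\cdot
\]
The next stability estimate is in the spirit of B{\l}ocki~\cite{blocki} and Berman~\cite{berman}.

\begin{proposition}\label{prop-stability}
Let $f\in C^2(\R^r)$ be convex, with $f(0)=0$, $\nabla f\in D$, and $\det\nabla^2f\ge(1-\theta)\rho$ for some $\theta\ge0$. Then:
\begin{itemize}
\item[\rm i)] $|f-V|\le CR^2\theta^\alpha$ on $B_R$, for all $R\ge1$.
\item[\rm ii)] $\nabla^2f\ge(1-\theta^{1/4})\nabla^2V$ outside a set over which the integral of $\rho$ is at most $C\theta^{1/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $0<\theta\le1/2$. Let $w=f-V$, so that $|\nabla w|\le C_0$. Choose a smooth convex function $\beta$ on $\R$ with $0\le\beta'\le1$, and $\beta''\ge c/R$ on $[-C_0R,C_0R]$. The function $V+\beta(w)$ has gradient in $D$, and Hessian $G+\beta''\nabla w\otimes\nabla w$, where $G=(1-\beta')\nabla^2V+\beta'\nabla^2f$. As $\det G\ge(1-\theta)\rho$, we get
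\[
(1-\theta)\int\rho\,\big(1+\beta''G^{-1}(\nabla w,\nabla w)\big)\le|D|=\int\rho.
\]
Hence, $\int_{B_R}G^{-1}(\nabla w,\nabla w)\le CR^{r+2}\theta$. Also, $\int_{B_R}\tr G\le\int_{B_R}\Delta(f+V)\le CR^{r-1}$. By the Cauchy--Schwarz inequality, the mean of $|\nabla w|$ over $B_R$ is at most $C(R\theta)^{1/2}$. The same then holds for $|\nabla w|^{2r}$, and Morrey's inequality gives (i).

Let $t_1\le\dots\le t_r$ be the eigenvalues of $\nabla^2f$ relative to $\nabla^2V$. Then
\[
\det\nabla^2\frac{f+V}2=\rho\sqrt{t_1\cdots t_r}\,\prod_i\frac{1+t_i}{2\sqrt{t_i}}\ge(1-\theta)\rho\Big(1+\frac{(1-t_1)_+^2}8\Big).
\]
The left side has integral at most $|D|$. So $\int\rho(1-t_1)_+^2\le C\theta$, which gives (ii).
\end{proof}

\section{Convex Translators to the $r$-th Mean Curvature Flow}\label{sec-translators}

For the graph of a function $u$, with its upward normal, the equation $H_r=\Theta$ reads
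\begin{equation}\label{eq-translator}
E(\nabla u,\nabla^2u)=1,\qquad E(P,S):=\jb P^{1-r}\sigma_r(g_P^{-1}S).
\end{equation}
It is elliptic at convex solutions, so that those of class $C^2$ are smooth.

\begin{definition}
A \emph{convex $r$-translator} is a steep convex function $u$ which is a $C^2$ solution of~\eqref{eq-translator} in the interior $\Omega\subset\R^n$ of its domain. It is \emph{strictly convex} if $\nabla^2u>0$. It is a \emph{wing} if, after a rotation of $\R^n$, the projection $D$ of $\Omega$ on $\R^r$ is bounded. We then say that $u$ is a wing \emph{over} $D$.
\end{definition}

\begin{remark}
Steepness says that the boundary of the epigraph is a complete $C^1$ hypersurface. It consists of the graph over $\Omega$ and, possibly, of a vertical part over $\partial\Omega$. Vertical parts already occur for $r=n$ (cf.~\cite{cdl}). The definition covers every complete convex $C^2$ hypersurface on which $H_r=\Theta\not\equiv0$.
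\end{remark}

We always write $h=u^*$. If $u$ is strictly convex, then $h$ is steep and smooth, and solves
\[
F(P,\nabla^2h)=1,\qquad F(P,A):=E(P,A^{-1})^{-1/r}=\jb P^{\frac{r-1}r}\Big(\frac{\sigma_n}{\sigma_m}\Big)^{1/r}(g_PA).
\]
As is well known, $F$ is increasing, concave, and homogeneous of degree one in $A>0$. The following two inequalities compare this equation with a Monge--Amp\`ere equation in $p$.

\begin{proposition}\label{prop-algebra}
Let $A>0$ have diagonal blocks $G$ and $Q$, of sizes $r$ and $m$. Then
\begin{equation}\label{eq-lower}
E(P,A^{-1})\det G\ge\rho_q+(M_q:G)\tr(g_qQ)^{-1}.
\end{equation}
If $Q\ge\tau I$ with $\tau\ge1$, then, with $C$ depending only on $n$ and a bound for $|q|$,
\begin{equation}\label{eq-upper}
\begin{split}
E(P,G^{-1}\oplus Q^{-1})\det G&\le\rho_q+(M_q:G)\tr Q^{-1}+C\tau^{-2}J(p,G)\\
&\le\rho_q+C\tau^{-1}J(p,G).
\end{split}
\end{equation}
\end{proposition}

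\begin{proof}
We take eigenvalues of quadratic forms with respect to $g_P$. The form $S_0=G^{-1}\oplus0$ has kernel $\R^m$, on which $g_P$ restricts to $g_q$. The $g_P$-orthogonal complement of the kernel consists of the vectors $(x,-(p\cdot x)q/\jb q^2)$, and there $g_P$ is given by $\hat g=I+p\otimes p/\jb q^2$. Since $\det\hat g=\jb P^2/\jb q^2$, we obtain
\begin{equation}\label{eq-cylinder}
E(P,S_0)=\rho_q/\det G,\qquad \sigma_{r-j}(S_0)=\sigma_r(S_0)\,\sigma_j(\hat gG).
\end{equation}

Given $S_1\ge0$, expand $\sigma_r(S_0+S_1)$ in powers of $S_1$. All terms are mixed discriminants, so they are nonnegative and increasing in $S_1$. The linear term is
\begin{equation}\label{eq-linear}
\sigma_r(S_0)\Big(\tr(\hat gG)\tr(g_q^{-1}S_1|_{\R^m})+\sum_{i=1}^r\frac{S_1(e_i,e_i)}{S_0(e_i,e_i)}\Big),
\end{equation}
where the $e_i$ are orthonormal eigenvectors of $S_0$ with nonzero eigenvalues.

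The form $S_1=A^{-1}-S_0$ satisfies $S_1\ge0$ and $S_1|_{\R^m}\ge Q^{-1}$. This proves~\eqref{eq-lower}.

For $S_1=0\oplus Q^{-1}$, the sum in~\eqref{eq-linear} equals
\[
\frac{Q^{-1}(q,q)\,G(p,p)}{\jb q^4}\le\tr(\hat gG)\frac{Q^{-1}(q,q)}{\jb q^2}=\tr(\hat gG)\big(\tr Q^{-1}-\tr(g_qQ)^{-1}\big).
\]
As $S_1\le\tau^{-1}g_P$, the term of order $j\ge2$ is at most $C\tau^{-j}\sigma_{r-j}(S_0)$. This proves~\eqref{eq-upper}.
\end{proof}

\begin{example}[\emph{tilted cylinders}]
By~\eqref{eq-cylinder}, the function $v(x)+\xi\cdot y+t$ is a wing over $D$ whenever $|\xi|=a$ and $t\in\R$. For $r=1$, these are the tilted grim reapers.
\end{example}

Every convex $r$-translator comes from a strictly convex one. Indeed, write the affine hull of $\dom h$ as $P_*+Y$, with $Y$ a linear subspace and $P_*\perp Y$. If $X'$ is the projection of $X$ on $Y$, then
\begin{equation}\label{eq-splitting}
u(X)=\jb{P_*}\,l\,\tilde u(X'/l)+P_*\cdot X,\qquad l=\jb{P_*}^{1/r},
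\end{equation}
and substitution shows that $\tilde u$ is a convex $r$-translator on $Y$, with $\dim Y\ge r$. The constant rank theorem of Bian and Guan~\cite{bg} states that the Hessian of a smooth convex solution of an elliptic equation such as~\eqref{eq-translator} has constant rank, provided $A\mapsto E(P,A^{-1})$ is convex. This is the case, since $F$ is concave. The gradient image of $\tilde u$ has interior points, and so $\nabla^2\tilde u>0$. If $\dim Y=r$, then~\eqref{eq-area} and~\eqref{eq-cylinder} show that the domain of $\tilde u$ has volume at most $\omega$, and is therefore bounded.

For a wing, $h$ is Lipschitz in $p$, so that $\dom h=\R^r\times\dom\phi$, where
\[
\phi(q):=h(0,q),\qquad \psi(y):=\phi^*(y)=\min_xu(x,y).
\]

\begin{proposition}\label{prop-domain}
If $u$ is a wing over $D$, then $|D|\ge\omega$, $\dom\phi\subset\overline B_a$, and $\Omega=D\times\R^m$. If $\dom\phi$ is a point, then $u$ is a tilted cylinder. If $u$ is strictly convex, then
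\begin{equation}\label{eq-slices}
|h(p,q)-V(p)-\phi(q)|\le CR^2\delta(q)^\alpha\qquad\text{for } R\ge1,\ |p|\le R,\ q\in\dom\phi.
\end{equation}
\end{proposition}

\begin{proof}
Let $q$ be in the relative interior of $\dom\phi$. By~\eqref{eq-lower} and~\eqref{eq-splitting}, $h(\cdot,q)$ is smooth, has gradient in $D$, and satisfies $\det\nabla_p^2h\ge\rho_q$. Integrating, we get $|D|\ge\omega\jb q$. Thus $\dom\phi\subset\overline B_a$, which implies that $u$ is $a$-Lipschitz in $y$ and $\Omega=D\times\R^m$.

If $\dom\phi=\{q\}$, both inequalities are equalities. Then $|q|=a$, and $h(\cdot,q)-V$ is constant by Proposition~\ref{prop-stability}. The same proposition, with $\theta=C\delta$, gives~\eqref{eq-slices} at interior points $q$. It extends to $\dom\phi$ by continuity along segments.
\end{proof}

The \emph{asymptotic cone} of $u$ is the recession cone of its epigraph.

\begin{theorem}\label{th-cone}
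The asymptotic cone of a convex $r$-translator in $\R^n\times\R$ has dimension at most $n-r+1$. Equality holds if and only if the translator is a wing.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop-domain}, the cone of a wing is $\{(0,y,t)\,;\,t\ge h_{\dom\phi}(y)\}$, which has dimension $m+1$. So it suffices to prove that $u$ is a wing if its cone has dimension at least $m+1$. By~\eqref{eq-splitting}, we may assume that $u$ is strictly convex.

The projection of the cone on $\R^n$ contains independent vectors $\xi_1,\dots,\xi_m$. We may assume that they span $\{0\}\times\R^m$, and we let $\xi$ be their sum. Let $D'$ be an open polytope whose vertices lie in the projection $D$ of $\Omega$ on $\R^r$. The function $u$ grows at most linearly in the directions $\xi_i$, and has an affine minorant. Hence, for large $t$, we have $|u|\le C_0t$ on $D'\times B_{2c_0t}(t\xi)$, with $c_0,C_0$ independent of $D'$. By convexity, $|\nabla_yu|\le2C_0/c_0$ on $D'\times B_{c_0t}(t\xi)$.

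For large $t$, the maximum in
\[
\bar u(x)=\max_{|y-t\xi|\le c_0t}\big(u(x,y)-t^{-1/2}|y-t\xi|^2\big),\qquad x\in D',
\]
is therefore attained at an interior point $y$. For almost every $x$, we then have $\nabla_xu=\nabla\bar u$ and $0<\nabla^2u\le\nabla^2\bar u\oplus2t^{-1/2}I$ at $(x,y)$. By~\eqref{eq-area}, \eqref{eq-upper}, and Proposition~\ref{prop-flux}-(i),
\[
|D'|\le C_1\big(1+t^{-1/2}|D'+B_1|\big),
\]
with $C_1$ independent of $D'$. Letting $t\to\infty$, we see that the convex domain $D$ has finite volume. Hence, it is bounded.
\end{proof}

\section{Compactness of Wings}\label{sec-compact}

We call a convex function $h$ a \emph{supersolution} if $F(P,\nabla^2H)\le1$ whenever $H$ is $C^2$, $\nabla^2H>0$, and $h-H$ has a finite local minimum at $P$. Boundary points of $\dom h$ are allowed. This property passes to limits. It holds for the Legendre transform of any convex $r$-translator $u$: the point $X=\nabla H(P)$ lies in $\Omega$ by steepness, and $\nabla u=P$ and $\nabla^2u\le(\nabla^2H)^{-1}$ there.

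Given $d>0$, it follows from~\eqref{eq-Gamma} and~\eqref{eq-upper}, by choosing successively $\Lambda$, $\tau$, and $R_d$ large, that
\begin{equation}\label{eq-barrier}
H_d:=\Gamma(p)+\tau|q|^2\quad\text{satisfies}\quad F(P,\nabla^2H_d)\ge2\quad\text{for }|p|\ge R_d,\ |q|\le a.
\end{equation}

\begin{proposition}\label{prop-bound}
Let $u$ be convex, with $B_d(x_0)\times\R^m\subset\dom u\subset\overline D\times\R^m$. Suppose that $h=u^*$ is a supersolution with domain in $\R^r\times\overline B_a$. Then
\[
u(x_0,y)\le\min_xu(x,y)+C(d)\qquad\text{for all }y\in\R^m.
\]
\end{proposition}

\begin{proof}
After a translation, $y=0$ and $\min_xu(x,0)=0$. Then $h\ge-C|p|$. Since $u(\cdot,0)$ is bounded on $B_{3d/4}(x_0)$, the function $h-x_0\cdot p-H_d$ tends to $+\infty$ with $|p|$. By~\eqref{eq-barrier}, it attains its minimum where $|p|<R_d$. Hence $h\ge x_0\cdot p-C(d)$, that is, $u(x_0,0)\le C(d)$.
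\end{proof}

The next result rests on a curvature estimate of Pogorelov type. Concavity inequalities like the one in its proof go back to Guan, Ren, and Wang~\cite{grw}; see also~\cite{lu}. The indefinite quadratic term in the cutoff function follows an idea of Mooney~\cite{mooney}.

\begin{proposition}\label{prop-compact}
Let $u_k$ be smooth steep convex functions with domains in a fixed cylinder $B_R\times\R^m$, converging to a function $u$ which is finite near the origin. Suppose that, for each $t_0$ and all large $k$, $u_k$ solves~\eqref{eq-translator} on the set $\{u_k^*(\nabla u_k)<t_0\}$. Then $u$ is a convex $r$-translator, and the convergence is smooth in the interior of its domain.
\end{proposition}

\begin{proof}
Fix $t_0$. Here, constants may depend on $t_0$ and on the sequence, but not on $k$, and we drop this index for now. Since $h\ge c|P|-C$, we have $|\nabla u|\le C$ and $\Theta\ge c$ where $h(\nabla u)\le t_0+1$. We work in this set. Let $\kappa_1\ge\dots\ge\kappa_n\ge0$ be the principal curvatures. We claim that
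\begin{equation}\label{eq-curvature}
\kappa_1\le C\qquad\text{where } h(\nabla u)\le t_0-1\text{ and }|y|\le t_0.
\end{equation}
This is clear for $r=1$, so let $r\ge2$.

Subscripts of functions on the graph denote covariant derivatives in a principal frame $e_i$. Put $T_i=\partial\log\sigma_r/\partial\kappa_i$, $Z=\sum T_i\kappa_i^2$, and $\|df\|^2=\sum T_if_i^2$. Convexity and $\sigma_r(\kappa)\le1$ give
\[
\kappa_r\le1,\qquad T_i\kappa_i\le1,\qquad \tfrac rn\kappa_1\le Z\le r\kappa_1,\qquad T_i\ge c\max_jT_j\ \text{ for }i\ge r.
\]
Define
\[
L_0f=\sum T_if_{ii}+\Theta^{-1}df(\partial_t^\top),\qquad Lf=L_0f+2\Theta^{-1}\sum T_i\Theta_if_i,
\]
where $\partial_t^\top$ is the tangential part of the vertical field. Let $\mathbf X$ be the position vector and $N$ the normal. Differentiating $\log\sigma_r=\log\Theta$, we get $L_0N=-ZN$ and $L_0(\mathbf X\cdot N)=-r-Z\,\mathbf X\cdot N$. Since $N=\Theta(-\nabla u,1)$ and $h(\nabla u)=-\mathbf X\cdot N/\Theta$, it follows that
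\[
L(h(\nabla u))=r/\Theta,\qquad L|\nabla u|^2\ge cZ,\qquad \|d|\nabla u|^2\|^2\le CZ,\qquad|L\mathbf X|\le C.
\]

The span of $e_r,\dots,e_n$ has dimension $m+1$. So it contains a unit vector with no $y$-component, whose $x$-component has length at least $\Theta$. Thus, $\sum T_i\big(C_2|dx(e_i)|^2-|dy(e_i)|^2\big)\ge0$ for some $C_2$. For a small fixed $\varepsilon$, set
\[
\eta=t_0-h(\nabla u)+\varepsilon(C_2|x|^2-|y|^2).
\]
By steepness, $\{\eta\ge0\}$ is a compact subset of $\{h(\nabla u)<t_0+1\}$. On it, $L\eta\ge-C$. Also, $\eta\ge1/2$ on the set in~\eqref{eq-curvature}.

Consider a maximum point of $\kappa_1\eta^\beta e^{\Lambda|\nabla u|^2}$ on $\{\eta\ge0\}$, at which we may assume $\kappa_1$ large. Let $\zeta\ge\kappa_1$ be the smooth function for which $\zeta\eta^\beta e^{\Lambda|\nabla u|^2}$ is identically this maximum. We shall prove that, at this point,
\begin{equation}\label{eq-jacobi}
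L_0\log\zeta\ge\frac1{2r}\|d\log\zeta\|^2-C\kappa_1.
\end{equation}
Let $\nu$ be the multiplicity of $\kappa_1$, and $A_{ij}$ the second fundamental form. By~\cite[Lemma 5]{bcd}, $A_{jli}=\zeta_i\delta_{jl}$ for $j,l\le\nu$, and
\[
\zeta_{ii}\ge A_{11ii}+2\sum_{l>\nu}\frac{A_{1li}^2}{\kappa_1-\kappa_l}\cdot
\]
Put $\xi_i=A_{ii1}$ and $\mathcal C=-d^2(\log\sigma_r)(\xi,\xi)\ge0$. Differentiating the equation twice and using Simons' identity, we obtain
\begin{align*}
L_0\zeta&\ge-C\kappa_1^2+\mathcal C+2\sum_{l>\nu}\frac{(T_l-T_1)\zeta_l^2+T_1\zeta_l^2+T_l\xi_l^2}{\kappa_1-\kappa_l}\\
&\ge-C\kappa_1^2+\mathcal C+\frac2{\kappa_1}\sum_{l>\nu}T_l(\zeta_l^2+\xi_l^2).
\end{align*}
If $\nu\ge2$, the Codazzi equations give $\zeta_i=0$ for $i\le\nu$, and~\eqref{eq-jacobi} follows.

If $\nu=1$, write $\sigma_r=U(\kappa_1+W)$, where $U=\sigma_{r-1}$ and $W=\sigma_r/\sigma_{r-1}$ are evaluated at $(\kappa_2,\dots,\kappa_n)$. The numbers
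\[
s_1=\frac{\xi_1+dW(\xi)}{\kappa_1+W}\quad\text{and}\quad s_2=\frac{dU(\xi)}U
\]
have sum $(\log\Theta)_1=O(\kappa_1)$. Since $W$ and $U^{1/(r-1)}$ are concave,
\[
\mathcal C\ge s_1^2+\frac{s_2^2}{r-1}\ge\Big(1+\frac1r\Big)s_1^2-C\kappa_1^2.
\]
As $\kappa_r\le1$, we have $0\le W\le C$, $0\le\partial_lW\le1$, and $\partial_lW\le C\partial_lU/U\le CT_l$. So $dW(\xi)^2\le C\sum_{l>1}T_l\xi_l^2$. For large $\kappa_1$, this yields
\[
\mathcal C+\frac2{\kappa_1}\sum_{l>1}T_l\xi_l^2\ge\Big(1+\frac1{2r}\Big)\frac{T_1\zeta_1^2}{\kappa_1}-C\kappa_1^2,
\]
and~\eqref{eq-jacobi} follows again.

By~\eqref{eq-jacobi}, $L\log\zeta\ge\frac1{4r}\|d\log\zeta\|^2-CZ$. Applying $d$ and $L$ to the constant function $\log\zeta+\beta\log\eta+\Lambda|\nabla u|^2$, we find
\[
0\ge\Big(\frac1{4r}-\frac2\beta\Big)\|d\log\zeta\|^2+\Big(c\Lambda-C-\frac{C\Lambda^2}\beta\Big)Z-\frac{C\beta}\eta\cdot
\]
Choosing first $\Lambda$ and then $\beta$ large, we get $\eta\kappa_1\le C$. This proves~\eqref{eq-curvature}.

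By~\eqref{eq-curvature}, the equation is locally uniformly elliptic along the sequence. Smooth convergence follows from the Evans--Krylov theorem, since $\sigma_r^{1/r}$ is concave.

Suppose that the limit $u$ is not steep. Then, at some boundary point $X_0$, $\partial u(X_0)$ contains a segment $P_0+te$, $0\le t\le1$, with $|e|=1$. Define $X_k(t)$ by
\[
X_k+\nabla u_k(X_k)=X_0+P_0+te.
\]
Then $X_k\to X_0$ uniformly, and $u_k^*(\nabla u_k)=X_k\cdot\nabla u_k-u_k$ is bounded above along these curves. By~\eqref{eq-curvature}, $e\cdot X_k'=(I+\nabla^2u_k)^{-1}(e,e)\ge c$, a contradiction.
\end{proof}

\begin{remark}\label{rem-compact}
By Propositions~\ref{prop-domain}--\ref{prop-compact}, any sequence of wings over $D$ with $\psi_k(0)$ bounded subconverges to a wing over $D$. The functions $\psi_k$ and $\phi_k$ converge to those of the limit.
\end{remark}

\section{Asymptotic Behavior of Wings}\label{sec-asymptotic}

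Let $\mathcal M_a$ be the set of nonzero finite measures on $\{\xi\in\R^m\,;\,|\xi|=a\}$. For $\mu\in\mathcal M_a$, put
\[
\psi_\mu(y)=\frac1\lambda\log\int e^{\lambda\xi\cdot y}\,d\mu(\xi).
\]
This function is convex and determines $\mu$. The closure of $\dom\psi_\mu^*$ is the convex hull of $\supp\mu$. Every positive solution of $\Delta U=\lambda^2a^2U$ on $\R^m$ has the form $e^{\lambda\psi_\mu}$ (cf.~\cite{cl}). Hence, the functions $\psi_\mu$ are precisely the entire solutions of~\eqref{eq-model}.

\begin{definition}\label{def-asymptotic}
A wing $u$ over $D$ is \emph{asymptotic to} $\mu\in\mathcal M_a$ if, for each $x\in D$, the function
\[
y\mapsto u(x,y)-v(x)-\psi_\mu(y)
\]
is bounded, and tends to zero along every sequence on which $|\nabla\psi_\mu(y)|\to a$.
\end{definition}

In the next two propositions, $u$ is a strictly convex wing over $D$, and $K$ is the interior of $\dom\phi$. Given $\ell>0$, we denote by $\chi_\ell$ the solution of~\eqref{eq-model} in $B_\ell\subset\R^m$ which equals $\psi$ on $\partial B_\ell$. It exists because the problem is linear in $e^{\lambda\chi_\ell}$.

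\begin{proposition}\label{prop-above}
One has $\chi_\ell\le(\phi-C\delta^\gamma)^*$ in $B_\ell$.
\end{proposition}

\begin{proof}
For $s\in\{1,\frac12,\frac14,\dots\}$, let $R=s^{-\alpha/6}$. Let $\varpi_s$ be the probability measure on $B_R$ with density $M:\nabla^2V/Z_s$, where $Z_s$ is the normalizing constant. By Proposition~\ref{prop-flux},
\[
Z_s\ge w_D-CR^{-1/2r}\ge w_D-Cs^\gamma\quad\text{and}\quad \varpi_s\le CR^3\rho\,dp.
\]
The function $\Phi_s(q)=\int(h(p,q)-V(p))\,d\varpi_s(p)$ is smooth and convex on $K$. By~\eqref{eq-slices},
\[
|\Phi_s-\phi|\le C_1e_s,\qquad e_s:=s^{\alpha/2}(1+\delta/s).
\]
Since $\delta$ is concave, $\Phi=\sup_s(\Phi_s-2C_1e_s)$ is convex. It satisfies $\phi-C\delta^\gamma\le\Phi\le\phi$. Locally, the supremum involves finitely many $s$, and it is attained only where $e_s\le3\min_{s'}e_{s'}$. For small $\delta$, this forces $c\delta\le s\le C\delta$.

Fix such $q$ and $s$, with $\delta$ small. Write $G=\nabla_p^2h$, $Q=\nabla_q^2h$, and $\mathcal T(Q)=\tr(g_qQ)^{-1}$. Integrating~\eqref{eq-lower} in $p$ and using~\eqref{eq-weights}, we get
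\[
\int\mathcal T(Q)\,M_q:G\,dp\le|D|-\omega\jb q\le\lambda w_D\delta(1+C\delta).
\]
By Proposition~\ref{prop-stability}-(ii), $G\ge(1-C\delta^{1/4})\nabla^2V$ on a set $\mathcal G$ with $\varpi_s(\mathcal G)\ge1-CR^3\delta^{1/2}$. The function $\mathcal T$ is convex, decreasing, and homogeneous of degree $-1$. So Jensen's inequality gives
\begin{equation}\label{eq-jensen}
\mathcal T(\nabla^2\Phi_s)\le\varpi_s(\mathcal G)^{-2}\int_{\mathcal G}\mathcal T(Q)\,d\varpi_s\le\lambda\delta(1+C\delta^\gamma).
\end{equation}

For $\Lambda\ge1$, let $Q_s$ be the Hessian of $\Phi_s-2C_1e_s-\Lambda\delta^\gamma$. Then
\[
Q_s\ge\nabla^2\Phi_s+c\Lambda\big(\delta^{\gamma-1}I+\delta^{\gamma-2}q\otimes q\big).
\]
Since $1/\mathcal T$ is superadditive, \eqref{eq-jensen} implies
\[
\tr Q_s^{-1}\le\mathcal T(Q_s)+Q_s^{-1}(q,q)\le\lambda\delta\,\frac{1+C\delta^\gamma}{1+c\Lambda\delta^\gamma}+C\delta^{2-\gamma}.
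\]
This is less than $\lambda\delta$ if $\delta\le\delta_0$ and $\Lambda$ is large, for a suitable constant $\delta_0$. Where $\delta\ge\delta_0$, we simply use $\tr Q_s^{-1}\le C/\Lambda$. Thus, we can fix $\Lambda$ so that, throughout $K$,
\begin{equation}\label{eq-strict}
\tr Q_s^{-1}<\lambda\delta\qquad\text{whenever $s$ attains the supremum in }\Phi.
\end{equation}

Let $\mathcal B\ge0$ be a smooth convex function on $K$ which tends to $+\infty$ at $\partial K$, and put $\phi_\varepsilon=\Phi-\Lambda\delta^\gamma+\varepsilon\mathcal B$. Suppose that $\chi_\ell-\phi_\varepsilon^*$ has an interior maximum at $y$. Then $y\in\partial\phi_\varepsilon(q)$ for some $q\in K$. A convex combination of the functions attaining the supremum at $q$ provides a smooth convex $\hat\phi\le\phi_\varepsilon$ with $\hat\phi(q)=\phi_\varepsilon(q)$ and $\nabla\hat\phi(q)=y$. Its Hessian at $q$ also satisfies~\eqref{eq-strict}. Since $\hat\phi^*\ge\phi_\varepsilon^*$, with equality at $y$, we get $\nabla\chi_\ell(y)=q$ and $\Delta\chi_\ell(y)<\lambda\delta(q)$. This contradicts~\eqref{eq-model}.

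Hence, the maximum is attained on $\partial B_\ell$. As $\varepsilon\to0$, $\phi_\varepsilon^*$ converges locally uniformly to $(\Phi-\Lambda\delta^\gamma)^*\ge\psi$. Therefore, $\chi_\ell\le(\Phi-\Lambda\delta^\gamma)^*$, and the result follows.
\end{proof}

\begin{proposition}\label{prop-below}
One has $q\cdot y-\chi_\ell(y)\le\phi(q)+C\delta(q)^\gamma$ for all $y\in B_\ell$ and $|q|\le a$.
\end{proposition}

\begin{proof}
By approximation, we may replace $\chi_\ell$ by the solution $\chi$ of the same boundary problem with $a$ replaced by some $a'<a$. Put
\[
\varphi(q)=\max_{|y'|\le\ell}(q\cdot y'-\chi(y')),\qquad q\in\R^m.
\]
Where $\varphi(q)>\phi(q)$, any maximizer $y'$ is an interior point, since $\chi=\psi$ on $\partial B_\ell$. There, $\nabla\chi=q$, $\nabla^2\chi\ge0$, and $\Delta\chi<\lambda\delta(q)$. Consequently:
\begin{itemize}
\item[$(*)$] If $\varphi(q)>\phi(q)$, then $\delta(q)>0$, and $\varphi$ is touched from below at $q$ by a quadratic function whose Hessian $Q_0>0$ satisfies $\tr Q_0^{-1}\le\lambda\delta(q)$.
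\end{itemize}

Let $\Lambda$ be large; the constants $c,C$ below do not depend on it. Suppose that $\phi-\varphi+\Lambda\delta^\gamma$ has a negative minimum, attained at $q_*$. Then $\delta_*:=\delta(q_*)>0$ by $(*)$. Set
\[
\tau=\gamma\Lambda\delta_*^{\gamma-1},\qquad R=(\Lambda\delta_*^{-\alpha})^{1/6},\qquad\eta=\Lambda^{-1/4}\delta_*^\gamma,
\]
and note that $\tau$ and $R$ are large. Consider the convex function
\[
\bar u(x)=\max_{y\in\R^m,\ |y'|\le\ell}\Big(u(x,y)-\chi(y')-\frac{|y-y'|^2}{4\tau}\Big),\qquad x\in D,
\]
and let $f=\bar u^*$. We shall show that $\det\nabla^2f$ has too little mass to satisfy~\eqref{eq-area}.

Taking Legendre transforms, we have
\begin{equation}\label{eq-contact}
h(p,q)\ge f(p)+\varphi(q)+\tau|q|^2
\end{equation}
everywhere. Equality holds at $(p,q)=\nabla u(x,y)$ whenever $y$ is a maximizer for $\bar u(x)$. For almost every $x\in D$, one has $p=\nabla\bar u(x)$ and $\nabla^2\bar u(x)\ge\nabla_x^2u(x,y)>0$. Fix such a point, and put $G=\nabla^2f(p)$. By~\eqref{eq-contact}, $\nabla^2h\ge G\oplus Q$, where we can take $Q=2\tau I$ in all cases, and $Q=Q_0+2\tau I$ when $(*)$ applies. So~\eqref{eq-upper} gives
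\begin{equation}\label{eq-det}
\det G\le\rho_q+(M_q:G)\tr Q^{-1}+C\tau^{-2}J(p,G).
\end{equation}

Suppose first that $|p|\le R$, and write $\delta(q)=t\delta_*$. Let $I_0=\phi-\varphi+\tau\delta$. By~\eqref{eq-contact}, $q$ minimizes $h(p,\cdot)-\varphi+\tau\delta$. Together with~\eqref{eq-slices} and the choice of $q_*$, this yields
\[
\Lambda\delta_*^\gamma\big(1+\gamma(t-1)-t^\gamma\big)\le I_0(q)-I_0(q_*)\le C\Lambda^{1/2}\delta_*^{\alpha/2}(1+t^\alpha).
\]
The expression in parentheses on the left is at least $c\min\{|t-1|,|t-1|^2\}$. As $\alpha/2\ge3\gamma$, it follows that $|t-1|\le C\eta$. Moreover,
\[
\phi(q)-\varphi(q)\le I_0(q)\le-(1-\gamma)\Lambda\delta_*^\gamma+C\Lambda^{1/2}\delta_*^{\alpha/2}<0.
\]
Thus $(*)$ applies, and $\tr Q^{-1}\le\lambda\delta_*(1+C\eta)/(1+c\Lambda\delta_*^\gamma)$. For large $\Lambda$, \eqref{eq-weights} and~\eqref{eq-det} now give
\begin{equation}\label{eq-core}
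\det G\le\rho_{q_*}+C\eta\delta_*\rho+\lambda\delta_*(1-c\delta_*^\gamma)\,M:G+C\tau^{-2}J\qquad(|p|\le R),
\end{equation}
where we take $c$ so small that $c\delta_*^\gamma<1$.

Next, \eqref{eq-weights} and~\eqref{eq-det} also give
\begin{equation}\label{eq-tail}
\det G\le\rho+C\tau^{-1}M:G+C\tau^{-2}J\qquad(|p|\ge\sqrt R).
\end{equation}
By~\eqref{eq-area} and Proposition~\ref{prop-flux}, $|D\setminus\partial f(B_{\sqrt R})|\le C(R^{-1/2}+\tau^{-1})$. Using Proposition~\ref{prop-flux}-(ii) again, we obtain
\[
\int_{|p|>R}M:\nabla^2f\le C(R^{-1/2r}+\tau^{-1/r})\le C\delta_*^{2\gamma}.
\]

Finally, insert~\eqref{eq-core} for $|p|\le R$ and~\eqref{eq-tail} for $|p|>R$ into~\eqref{eq-area}. In the latter, use $\rho\le\rho_{q_*}+C\delta_*\rho$. We get
\begin{align*}
|D|-\omega\jb{q_*}&\le\lambda w_D\delta_*(1-c\delta_*^\gamma)+C\big(\eta\delta_*+\delta_*/R+\tau^{-1}\delta_*^{2\gamma}+\tau^{-2}\big)\\
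&\le\lambda w_D\delta_*-(c-C\Lambda^{-1/6})\delta_*^{1+\gamma}.
\end{align*}
For $\Lambda$ large, depending only on $n$, $r$, and $D$, this contradicts the last line of~\eqref{eq-weights}. Hence, $\varphi\le\phi+\Lambda\delta^\gamma$.
\end{proof}

\begin{remark}\label{rem-reduction}
The constants~\eqref{eq-constants} are compatible with the splitting~\eqref{eq-splitting}. If $u$ is a wing over $D$, then $P_*=(0,q_*)$, and $\tilde u$ is a wing over $D/l$, unless $u$ is a tilted cylinder. Its constants are $\tilde b=b/\jb{q_*}$ and $\tilde\lambda=\jb{q_*}l\lambda$. The map $\tilde q\mapsto q=q_*+\jb{q_*}\tilde q$ satisfies $\delta(q)=\jb{q_*}^2\tilde\delta(\tilde q)$. If it sends $\tilde\mu$ to $\mu$, then $\psi_{\tilde\mu}$ and $\psi_\mu$ are related as in~\eqref{eq-splitting}.
\end{remark}

\begin{theorem}\label{th-asymptotic}
Every wing over $D$ is asymptotic to exactly one $\mu\in\mathcal M_a$, and
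\begin{equation}\label{eq-main}
\psi_\mu^*-C\delta^\gamma\le\phi\le\psi_\mu^*+C\delta^\gamma\qquad\text{on }\overline B_a
\end{equation}
for some $C$. For strictly convex wings, $C$ depends only on $n$, $r$, and $D$.
\end{theorem}

\begin{proof}
Let $u$ be strictly convex. By Propositions~\ref{prop-above} and~\ref{prop-below}, $|\chi_\ell-\psi|\le C$. So, as $\ell\to\infty$, the functions $\chi_\ell$ subconverge to an entire solution $\psi_\mu$ of~\eqref{eq-model}, and the two propositions give~\eqref{eq-main}. By Remark~\ref{rem-reduction}, \eqref{eq-main} holds for every wing, with tilted cylinders corresponding to point masses.

We now show that~\eqref{eq-main} implies that $u$ is asymptotic to $\mu$. Boundedness follows from Proposition~\ref{prop-bound}. Given points $y_k$, the wings $u(x,y+y_k)-\psi_\mu(y_k)$ satisfy~\eqref{eq-main}, with the same $C$, for the probability measures
\[
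\mu_k=e^{\lambda(\xi\cdot y_k-\psi_\mu(y_k))}\mu,
\]
whose barycenters are $\nabla\psi_\mu(y_k)$. If $|\nabla\psi_\mu(y_k)|\to a$, then $\mu_k$ subconverges to the unit mass at some $\xi$. By Remark~\ref{rem-compact}, the wings subconverge to one with $\dom\phi=\{\xi\}$ and $\phi(\xi)=0$. This is $v(x)+\xi\cdot y$, as required.

Finally, suppose that $u$ is also asymptotic to $\mu'$. Let $s_0$ be the supremum of the bounded function $\psi_{\mu'}-\psi_\mu$. Translating along a maximizing sequence as above, we obtain limits $\psi_{\bar\mu'}$ and $\psi_{\bar\mu}$ whose difference attains the maximum $s_0$. By the strong maximum principle, this difference is constant. Along the ray through a point of $\supp\bar\mu$, one has $|\nabla\psi_{\bar\mu}|\to a$. A diagonal argument thus gives a sequence on which $\psi_{\mu'}-\psi_\mu\to s_0$, while $|\nabla\psi_\mu|$ and $|\nabla\psi_{\mu'}|$ tend to $a$. Hence $s_0=0$. By symmetry, $\mu=\mu'$.
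\end{proof}

\section{Existence of Wings}\label{sec-existence}

We obtain wings as limits of closed hypersurfaces. We identify $\R^n$ with the open lower hemisphere of $\s^n$ by $P\mapsto(P,-1)/\jb P$. To a function $s$ on $\s^n$, we associate the function $\jb Ps$ on $\R^n$. If $s$ is the support function of a convex body, this is the Legendre transform of the function whose graph is the lower boundary of the body. Setting $\mathcal R[s]=\operatorname{Hess}s+sI$ and $\mathcal F=(\sigma_n/\sigma_m)^{1/r}$, the equation $F=1$ becomes $\mathcal F(\mathcal R[s])=\jb P^{1/r}$.

\begin{proposition}\label{prop-closed}
Let $\mathcal O\subset\R^n$ be bounded, open, and convex. Let $\underline s<\overline s$ be continuous functions on $\s^n$. Suppose that $\jb P\overline s$ is a convex supersolution, and that $\underline s$ is smooth, with $\mathcal R[\underline s]>0$ on $\s^n$ and $\mathcal F(\mathcal R[\underline s])>\jb P^{1/r}$ on $\overline{\mathcal O}$. Then there are smooth functions $s_k$, with $\mathcal R[s_k]>0$ on $\s^n$ and $\mathcal F(\mathcal R[s_k])=\jb P^{1/r}$ on $\mathcal O$, converging uniformly to a function $s$ such that $\underline s\le s\le\overline s$ and $\jb Ps$ is a supersolution.
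\end{proposition}

\begin{proof}
Choose a smooth $f$ with $0<f<\mathcal F(\mathcal R[\underline s])$, such that $f\le\jb P^{1/r}$ on $\R^n$, with equality on $\mathcal O$. Choose a smooth $\zeta\ge0$ vanishing exactly on $\overline{\mathcal O}$, and smooth $\overline s_\varepsilon$ converging uniformly to $\overline s$. For small $\varepsilon$, consider the flow
\[
\partial_ts=\log\mathcal F(\mathcal R[s])-\log\Psi,\qquad\Psi=f+\zeta e^{(s-\overline s_\varepsilon)/\varepsilon},\qquad s|_{t=0}=\underline s.
\]
Initially $\partial_ts>0$, and this persists by the maximum principle. So $\mathcal F\ge\Psi$, and
\begin{equation}\label{eq-penalty}
\int_{\s^n}\Psi\le C\int_{\s^n}\tr\mathcal R=Cn\int_{\s^n}s.
\end{equation}
Here, constants depend on the data of the proposition. As $s$ is a support function, $s\ge c\max s$ on a set over which $\int\zeta\ge c$. Hence, \eqref{eq-penalty} bounds $s$, and thus its gradient, independently of $t$ and $\varepsilon$.

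Consider a maximum of $\Delta s-s$ over $\s^n\times[0,t]$ which is attained at a positive time, and at which $\Delta s\ge0$. We use the identity $\Delta\mathcal R=\operatorname{Hess}\tr\mathcal R+n\mathcal R-(\tr\mathcal R)I$, the concavity of $\mathcal F$, and $\partial\Psi/\partial s\ge0$. They give, at this point,
\[
\log\mathcal F+\big(\tr\mathcal R+(n+1)s\big)\frac{\sum_i\mathcal F^{ii}}{\mathcal F}\le C_\varepsilon,
\]
where $\mathcal F^{ij}=\partial\mathcal F/\partial\mathcal R_{ij}$. Since $\sum_i\mathcal F^{ii}\ge\mathcal F(I)$ and $\mathcal F\ge\min f$, this bounds $\tr\mathcal R$. The lower bound for $\mathcal F$ then bounds $\mathcal R$ from below. By Krylov's estimates, the flow exists for all time, with uniform bounds. It increases to a smooth solution $s_\varepsilon$ of $\mathcal F=\Psi$.

Let $s$ be a uniform limit of $s_\varepsilon$ along a sequence $\varepsilon\to0$. By~\eqref{eq-penalty}, $s\le\overline s$ outside $\mathcal O$. For $\theta>0$, the function $\jb P((1+\theta)s_\varepsilon-\overline s)$ has no local maximum in $\mathcal O$, because $\jb P\overline s$ is a supersolution. So $s\le\overline s$ everywhere.

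At points where $s=\overline s$, the supersolution property of $\jb Ps$ is inherited from $\overline s$. Near any other point, $\Psi\to f\le\jb P^{1/r}$ uniformly, and the property follows by passing to the limit.
\end{proof}

\begin{theorem}\label{th-existence}
Let $D\subset\R^r$ be a bounded convex domain with $|D|\ge\omega$. For every $\mu\in\mathcal M_a$, there is a wing over $D$ which is asymptotic to $\mu$.
\end{theorem}

\begin{proof}
If $a=0$, a vertical translate of $v$ will do. So let $a>0$. Suppose first that $\supp\mu$ is the vertex set of an $m$-simplex $K$.

Given $j\in\mathbb N$, choose $0<\varepsilon<1/j$ with $(1+\varepsilon)\nabla V(\overline B_{b(j+1)})\subset D$, and consider
\[
H(p,q)=(1+\varepsilon)\frac{\jb q}b\,V\Big(\frac{bp}{\jb q}\Big)+\tau|q|^2.
\]
We have $\det\nabla_p^2H=(1+\varepsilon)^rb\rho_q/\jb q$, which exceeds $\rho_q$ for $|q|\le a_j$, for some $a_j>a$. Put $\mathcal O_j=B_j\times B_{a_j}$. By~\eqref{eq-cylinder}, for large $\tau$ we have $\nabla^2H>0$ and $F(P,\nabla^2H)>1$ on a small compact convex neighborhood of $\overline{\mathcal O}_j$. Let $L_j\subset\R^n\times\R$ be the convex hull of the points $(\nabla H,P\cdot\nabla H-H)$, for $P$ in this neighborhood. Its support function corresponds to $H$ there. Its projections $D_j$ on $\R^r$ are compact subsets of $D$ which converge to $\overline D$.

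For large $\ell$, let
\[
\overline H(p,q)=V(p)+\ell\dist(q,K).
\]
This is a supersolution. Indeed, if $q$ is not a vertex of $K$, then $\dist(\cdot,K)$ is affine on an open segment through $q$, so there are no test functions. At the vertices, $|q|=a$, and we apply~\eqref{eq-lower}.

The function $\overline H$ corresponds to the support function $\overline s$ of the set
\[
\{(x,y,t)\,;\,t\ge v(x)+h_K(y),\ |y|\le\ell\},
\]
and $\overline s$ is continuous on the closed lower hemisphere. For some $c_j$, and after a vertical translation of $L_j$, both independent of $\ell$, the interior of this set contains the convex body
\[
L_j+\{(0,y,t)\,;\,|y|\le\ell-c_j,\ h_K(y)\le t\le a\ell\}.
\]
We obtain $\underline s$ by mollifying the support function of this body over the rotation group and adding a small constant. Then we extend $\overline s$ continuously to $\s^n$, keeping $\overline s>\underline s$. Proposition~\ref{prop-closed} provides a supersolution $h$ with
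\[
h_{D_j}(p)+(\ell-c_j)\dist(q,K)-C_j\jb q\le h\le\overline H.
\]
As $\ell\to\infty$, these functions subconverge to a supersolution $h_j$ with domain $\R^r\times K$. The function $u_j=h_j^*$ satisfies $D_j\times\R^m\subset\dom u_j\subset\overline D\times\R^m$.

Fix an interior point $q_0$ of $K$. Subtract from $h_j$ an affine function of $q$ which supports $h_j(0,\cdot)$ at $q_0$. This amounts to a translation, after which $u_j\ge q_0\cdot y$ and $\min_xu_j(x,0)=0$. By Proposition~\ref{prop-bound}, $u_j$ subconverges to a function $u\ge q_0\cdot y$ whose domain has interior $D\times\R^m$. Moreover, $h_j\ge c|p|-C$ for large $j$.

Thus, $\{h_j\le t_j\}$ is a compact subset of $\mathcal O_j$, for some $t_j\to\infty$. A diagonal sequence of the smooth approximations given by Proposition~\ref{prop-closed} therefore satisfies the hypotheses of Proposition~\ref{prop-compact}. Hence, $u$ is a wing over $D$, with $q_0\in\dom\phi\subset K$.

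By Theorem~\ref{th-asymptotic}, the measure of $u$ is supported in $K\cap\{|\xi|=a\}$, which is the vertex set. The convex hull of its support contains $q_0$, so it charges every vertex. Translations multiply it by the functions $e^{\lambda(t+\xi\cdot y)}$, and so produce every measure with this support.

Next, let $\mu$ have $k$ atoms which affinely span $\R^m$. Regard $\R^m$ as a subspace of $\R^{k-1}$, and note that $a$ and $\lambda$ do not depend on $m$. Perturb the atoms, on the sphere of radius $a$ of $\R^{k-1}$, into the vertices of a simplex. The corresponding wings are strictly convex, so they satisfy~\eqref{eq-main} uniformly. By Remark~\ref{rem-compact}, they subconverge to a wing satisfying~\eqref{eq-main} for $\mu$. As $\dom\phi\subset\R^m$, it does not depend on the additional variables. So it defines a strictly convex wing on $D\times\R^m$ which is asymptotic to $\mu$.

Such measures are weakly dense in $\mathcal M_a$. A last application of~\eqref{eq-main} and Remark~\ref{rem-compact} completes the proof.
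\end{proof}

\begin{remark}\label{rem-complete}
If each point of $\partial D$ lies on the boundary of a ball containing $D$, then every wing over $D$ is a complete smooth graph. Indeed, let $D\subset B_R(x_1)$, and fix $q$ in the relative interior of $\dom\phi$. For small $\varepsilon$ and $R<R'<2R$, the function $x_1\cdot p+R'|p|-\varepsilon\log|p|$ has Hessian determinant less than $\rho_q$ on $|p|\ge1$. Comparing it with $h(\cdot,q)$ and letting $R'\to R$, we get $h(p,q)\le x_1\cdot p+R|p|-\varepsilon\log|p|+C'$ there. Therefore,
\[
u(x,y)\ge q\cdot y-\varepsilon\log(R-|x-x_1|)-C'-1
\]
near $\partial B_R(x_1)$, and $u\to+\infty$ at $\partial\Omega$.
\end{remark}

\section{Uniqueness Results}\label{sec-uniqueness}

It remains to show that a wing is determined by its measure.

\begin{proposition}\label{prop-unique}
Two wings $u_1$, $u_2$ over $D$ which are asymptotic to the same measure coincide.
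\end{proposition}

\begin{proof}
By Theorem~\ref{th-asymptotic}, $\phi_1$ and $\phi_2$ have the same domain, on which
\begin{equation}\label{eq-close}
|\phi_1-\phi_2|\le C\delta^\gamma.
\end{equation}
By Remark~\ref{rem-reduction}, we may assume that both wings are strictly convex. Take $B_d\subset D$, and let $H_d$ and $R_d$ be as in~\eqref{eq-barrier}. By~\eqref{eq-slices},
\[
s_0:=\sup\{h_1(p,q)-h_2(p,q)\,;\,|p|\le R_d,\ q\in\operatorname{int}\dom\phi_1\}
\]
is finite. Below, constants may depend on $u_1$ and $u_2$.

We claim that $u_2\le u_1+s_0$. For $0<t<1$, put $\tilde h=(1-t)h_1+tH_d$. By concavity, $F(P,\nabla^2\tilde h)\ge1+t$ for $|p|\ge R_d$. Also, $\tilde h\le h_1+Ct$ for $|p|\le R_d$. The function $\tilde u=\tilde h^*$ is smooth and steep on $\tilde D\times\R^m$, where $\tilde D=(1-t)D+tB_{d/2}$ has compact closure in $D$.

Since $\tilde u\ge\psi_1-C$, Proposition~\ref{prop-bound} shows that $u_2-\tilde u$ and $|\nabla_xu_2|$ are bounded above on $\tilde D\times\R^m$. So, for $\varepsilon>0$, the function $u_2-\tilde u-\varepsilon\jb y$ attains its maximum at some point $X$, which is interior by steepness. Let $P=(p,q)=\nabla u_2(X)$. At $X$, we have
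\[
\nabla_x\tilde u=p,\qquad|\nabla_y\tilde u-q|\le\varepsilon,\qquad\nabla^2u_2\le\nabla^2\tilde u+\varepsilon I.
\]
Both $p$ and $\nabla^2\tilde u\le(t\nabla^2H_d)^{-1}$ are bounded there, independently of $\varepsilon$. If $|p|\ge R_d$, we would get
\[
1=E(\nabla u_2,\nabla^2u_2)\le(1+t)^{-r}+C(t)\varepsilon,
\]
which is false for small $\varepsilon$. Hence $|p|<R_d$, and
\[
u_2(X)-\tilde u(X)\le\tilde h(P)-h_2(P)\le s_0+Ct.
\]
Letting $\varepsilon\to0$, we get $\tilde h\le h_2+s_0+Ct$ everywhere. Letting $t\to0$ proves the claim.

Now let $P_k$ be a maximizing sequence for $s_0$, and put $(x_k,y_k)=\nabla h_1(P_k)$. At these points, $u_2-u_1\ge(h_1-h_2)(P_k)\to s_0$. By Remark~\ref{rem-compact}, the wings $u_i(x,y+y_k)-\psi_1(y_k)$ subconverge to wings $\bar u_i$ over $D$. Since $P_k$ is bounded and $\bar u_1$ is steep, $x_k$ subconverges to an interior point of $D$. So $\bar u_2-\bar u_1$ attains its maximum $s_0$, and is constant by the strong maximum principle.

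Inequality~\eqref{eq-close} passes to the limit, and gives $|s_0|\le C\delta^\gamma$ on $\dom\bar\phi_1$. By Theorem~\ref{th-asymptotic}, the closure of this domain contains points where $\delta=0$. Hence $s_0=0$, and $u_2\le u_1$. By symmetry, $u_1=u_2$.
\end{proof}

We can now state the classification.

\begin{theorem}\label{th-classification}
Let $1\le r<n$. The convex $r$-translators in $\R^n\times\R$ whose asymptotic cone has dimension $n-r+1$ are the wings. A bounded convex domain $D\subset\R^r$ carries a wing if and only if $|D|\ge|\s^r|/2$. In that case, with $a$ and $\lambda$ as in~\eqref{eq-constants}, the following hold:
\begin{itemize}
\item[\rm i)] For each nonzero finite measure $\mu$ on $\{\xi\in\R^{n-r}\,;\,|\xi|=a\}$, there is exactly one wing $u_\mu$ over $D$ which is asymptotic to $\mu$. The map $\mu\mapsto u_\mu$ is a bijection onto the set of all wings over $D$.
\item[\rm ii)] The asymptotic cone of $u_\mu$ is $\{(0,y,t)\,;\,t\ge\xi\cdot y\ \text{for all }\xi\in\supp\mu\}$. The wing $u_\mu$ is strictly convex if and only if $\supp\mu$ lies in no affine hyperplane.
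\item[\rm iii)] Up to translations, the strictly convex wings over $D$ with a given asymptotic cone as in {\rm(ii)} having $k<\infty$ facets depend on exactly $k-(n-r+1)$ parameters.
\item[\rm iv)] The wing $u_\mu$ is invariant by all symmetries of $D$, and by all orthogonal maps of $\R^{n-r}$ which preserve $\mu$.
\end{itemize}
\end{theorem}

\begin{proof}
The first assertions and (i) combine Theorems~\ref{th-cone}--\ref{th-existence} with Propositions~\ref{prop-domain} and~\ref{prop-unique}. By~\eqref{eq-main}, the closure of $\dom\phi$ is the convex hull of $\supp\mu$. With~\eqref{eq-splitting}, this gives (ii). In (iii), $\mu$ has $k$ prescribed atoms, and translations add affine functions of $\xi$ to the logarithms of their masses. Item (iv) follows from uniqueness.
\end{proof}

\begin{remark}
For $r=1$, Wang's dichotomy~\cite[Corollary 2.2]{wang} shows that Theorem~\ref{th-classification} describes all complete convex translating graphs which are not entire.
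\end{remark}

We conclude with the analogue of the theorem on $\Delta$-wings of~\cite{himw}.

\begin{theorem}\label{th-delta}
Let $r=n-1$, and let $D\subset\R^{n-1}$ be a bounded convex domain with $|D|\ge\omega$. If $|D|=\omega$, the only wing over $D$, up to translations, is the cylinder $v(x)$. If $|D|>\omega$, there are exactly three: the tilted cylinders $v(x)\pm ay$, and one strictly convex wing. After a translation, the latter is even in $y$ and satisfies
\[
\lim_{|y|\to\infty}\big(u(x,y)-a|y|\big)=v(x),\qquad x\in D.
\]
\end{theorem}

\begin{proof}
Here $m=1$, so that $\mu$ is supported in $\{-a,a\}$. Point masses give the cylinders. If $a>0$ and both points are charged, a translation makes both masses equal to $1$. Then $\psi_\mu(y)=\lambda^{-1}\log(2\cosh\lambda ay)$, and the result follows from Theorem~\ref{th-classification}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abs} H. Alencar, G. P. Bessa, G. Silva Neto: Half-space theorems for translating solitons of the $r$-mean curvature flow. arXiv:2601.08661.

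\bibitem{bl} R. H. Bamler, Y. Lai: Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture. arXiv:2512.24524.

\bibitem{berman} R. J. Berman: Convergence rates for discretized Monge--Amp\`ere equations and quantitative stability of optimal transport. Found. Comput. Math. 21 (2021).

\bibitem{bg} B. Bian, P. Guan: A microscopic convexity principle for nonlinear partial differential equations. Invent. Math. 177 (2009).

\bibitem{blocki} Z. B{\l}ocki: Uniqueness and stability for the complex Monge--Amp\`ere equation on compact K\"ahler manifolds. Indiana Univ. Math. J. 52 (2003).

\bibitem{blt1} T. Bourni, M. Langford, G. Tinaglia: On the existence of translating solutions of mean curvature flow in slab regions. Anal. PDE 13 (2020).

\bibitem{blt2} T. Bourni, M. Langford, G. Tinaglia: Ancient mean curvature flows out of polytopes. Geom. Topol. 26 (2022).

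\bibitem{bcd} S. Brendle, K. Choi, P. Daskalopoulos: Asymptotic behavior of flows by powers of the Gaussian curvature. Acta Math. 219 (2017).

\bibitem{cl} L. A. Caffarelli, W. Littman: Representation formulas for solutions to $\Delta u-u=0$ in $\R^n$. In: Studies in Partial Differential Equations, MAA Stud. Math. 23 (1982).

\bibitem{cdl} K. Choi, P. Daskalopoulos, K.-A. Lee: Translating solutions to the Gauss curvature flow with flat sides. Anal. PDE 14 (2021).

\bibitem{cef} D. Cordero-Erausquin, A. Figalli: Regularity of monotone transport maps between unbounded domains. Discrete Contin. Dyn. Syst. 39 (2019).

\bibitem{dlp} R. F. de Lima, G. Pipoli: Translators to higher order mean curvature flows in $\R^n\times\R$ and $\mathbb H^n\times\R$. arXiv:2211.03918.

\bibitem{ldf} J. H. S. de Lira, R. R. de Farias: Translating solitons to higher order mean curvature flows in Riemannian products. arXiv:2604.18974.

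\bibitem{grw} P. Guan, C. Ren, Z. Wang: Global $C^2$-estimates for convex solutions of curvature equations. Comm. Pure Appl. Math. 68 (2015).

\bibitem{himw} D. Hoffman, T. Ilmanen, F. Mart\'in, B. White: Graphical translators for mean curvature flow. Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{lu} S. Lu: Curvature estimates for semi-convex solutions of Hessian equations in hyperbolic space. Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{lwzz} T. Luo, Y. Wei, R. Zhang, R. Zhou: Entropy and round-point convergence for the $\sigma_k$-curvature flow. arXiv:2611.03249.

\bibitem{mccann} R. J. McCann: A convexity principle for interacting gases. Adv. Math. 128 (1997).

\bibitem{mrr} R. Monneau, J.-M. Roquejoffre, V. Roussier-Michon: Travelling graphs for the forced mean curvature motion in an arbitrary space dimension. Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

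\bibitem{mooney} C. Mooney: Strict $2$-convexity of convex solutions to the quadratic Hessian equation. Proc. Amer. Math. Soc. 149 (2021).

\bibitem{rl} S. Rengaswami, M. Langford: Ancient pancake solutions to fully nonlinear curvature flows. arXiv:2303.09078.

\bibitem{rock} R. T. Rockafellar: Convex Analysis. Princeton University Press (1970).

\bibitem{rw} R. T. Rockafellar, R. J.-B. Wets: Variational Analysis. Springer (1998).

\bibitem{sx} J. Spruck, L. Xiao: Complete translating solitons to the mean curvature flow in $\R^3$ with nonnegative mean curvature. Amer. J. Math. 142 (2020).

\bibitem{torres} J. Torres Santaella: Rotationally symmetric translating solitons of fully nonlinear extrinsic geometric flows: classification and applications. arXiv:2512.23623.

\bibitem{urbas} J. Urbas: Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers. Math. Ann. 311 (1998), 251--274.

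\bibitem{wang} X.-J. Wang: Convex solutions to the mean curvature flow. Ann. of Math. 173 (2011).

\end{thebibliography}

\end{document}
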